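\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}

\title{On integral forms for regular vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}\newtheorem{rema}{Remark}[section]
\theoremstyle{plain}\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
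\newcommand{\tV}{\widetilde{V}}
\newcommand{\tom}{\widetilde{\omega}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every rational $C_2$-cofinite vertex operator algebra of CFT type has an integral form over the ring of integers of a number field, as do its irreducible modules. We determine exactly which multiples of the conformal vector such a form can contain. The main step is a proof of the deformation rigidity conjecture for these algebras: all their first-order deformations are trivial. Finally, we show that a form over $\Z$ need not exist, and that no single number field suffices.
\end{abstract}

\section{Introduction}

To reduce a vertex operator algebra modulo a prime, one first needs an integral form. For semisimple Lie algebras such forms are supplied by Chevalley's theorem. It is natural to ask for a theorem of the same scope for regular vertex operator algebras, that is, for those which are rational, $C_2$-cofinite and of CFT type. This class contains all strongly rational vertex operator algebras. It has not been classified, and it is not evident that the structure constants of its members can even be made algebraic.

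Integral forms have so far been obtained from explicit descriptions of particular algebras. Lattice algebras were treated in \cite{B} and \cite{DG}, and the moonshine module in \cite{DG} and \cite{C}. McRae \cite{M1} used generating sets to construct forms of lattice algebras, of affine algebras at integral level, and of their modules; see \cite{M2}, \cite{Gr} and \cite{GZ} for Virasoro algebras and affine superalgebras. He also showed that an integral form generated by Virasoro lowest weight vectors, whose rational span contains the conformal vector $\omega$, can be enlarged to contain $k\omega$ whenever $k\in\Z$ and $k^2c\in2\Z$, where $c$ is the central charge. In this paper we prove that \emph{every} regular vertex operator algebra has a form over the ring of integers of some number field. If $\omega\neq0$, the form can be chosen to contain $k\omega$ if and only if $k$ and $k^2c/2$ are algebraic integers. The full statement, which includes modules and finite automorphism groups, is Theorem \ref{main}.

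In Section 2 we fix terminology and prove two general results about forms. In Section 3 we pass from a form over a number field to a form over its ring of integers. Here we need only a finite set of strong generators, which need not be lowest weight vectors.

Sections 4 and 5 prove that a regular vertex operator algebra has no nontrivial first-order deformation (Theorem \ref{rigid}). For strongly rational algebras this is the deformation rigidity conjecture stated by Linshaw and Qi \cite{LQ}, who trace it to problems posed by Huang. They proved it for affine algebras at positive integral level, and the Virasoro minimal models are treated in \cite{PR}. We use a truncation of the chiral chain complex of an elliptic curve \cite{BD}. This complex was studied by van Ekeren and Heluani \cite{EH1}, \cite{EH2}, who attached trace cocycles to self-extensions of modules and proved finiteness of the first homology under additional hypotheses. A deformation gives such a trace cocycle. We use the failure of modularity of the Eisenstein series $E_2$ to obtain a second cocycle, and from its degeneration to genus zero we construct a trivialization of the deformation. Han \cite{Ha} recently used formal traces and $E_2$ in a similar way, one cohomological degree lower, to prove that derivations of regular vertex operator algebras are inner. The main additional ingredients here are Proposition \ref{node}, which turns a cocycle into a trivialization, and Proposition \ref{finite}, which gives the necessary finiteness without extra hypotheses.

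In Section 6 we deduce that regular vertex operator algebras are defined over number fields and prove the main theorem. We then construct, for each prime $p\geq5$, a strongly rational vertex operator algebra all of whose fields of definition contain $\cos(2\pi/p)$. Thus the main theorem is false with $\Z$ in place of a ring of algebraic integers.

\section{Forms of vertex algebras and modules}

We follow \cite{LL} for vertex algebras and write $Y(a,x)=\sum_n a_nx^{-n-1}$. The translation operator $a\mapsto a_{-2}\one$ is denoted by $T$ and the grading operator by $H$. For homogeneous $a$ we set $o(a)=a_{\wt a-1}$, and we extend $o$ linearly. A vertex operator algebra $V$ is of \textit{CFT type} if $V=\bigoplus_{n\geq0}V_n$ and $V_0=\C\one$. In this case $\chi(v)$ denotes the coefficient of $\one$ in $v\in V$.

We call $V$ \textit{regular} if it is of CFT type and every weak $V$-module is a direct sum of irreducible ordinary modules. For algebras of CFT type, this is equivalent to rationality together with finite codimension of $C_2(V)=\mathrm{span}\{a_{-2}b\}$ (\cite{Li1}, \cite{ABD}). A regular $V$ is simple, since one of its irreducible summands contains $\one$. We recall from \cite{Z} that
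\begin{equation}
 Y[a,z]=Y(e^{zH}a,e^z-1)=\sum_n a[n]z^{-n-1}
\end{equation}
is a second vertex algebra structure on $V$, with translation operator $T+H$. Zhu's algebra $A(V)$ is a quotient of $V$ whose relations and product are residues of $Y[a,z]b$ against fixed series. It acts by the operators $o(a)$ on the lowest weight space $W(0)$ of each irreducible module $W$, and this action is irreducible. If $V$ is regular, then $A(V)$ is finite dimensional and semisimple.

Let $\cO$ be either a subfield of $\C$ or the ring of integers $\cO_K$ of a number field $K\subset\C$. An \textit{$\cO$-form} of a graded vector space $W$ is a graded $\cO$-submodule $W_\cO$, finitely generated in each degree, such that $\C\otimes_\cO W_\cO\rightarrow W$ is an isomorphism. An $\cO$-form $V_\cO$ of a vertex operator algebra is also required to contain $\one$ and to be closed under all products. An $\cO$-form of a module is required to be stable under the modes of $V_\cO$. For $\cO=\Z$ these are the integral forms of \cite{M1}.

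If $S\subset V$ consists of homogeneous vectors of positive weight, a \textit{monomial} in $S$ is a vector $s^1_{-n_1}\cdots s^r_{-n_r}\one$ with $r\geq0$, $s^i\in S$ and $n_i\geq1$. The set $S$ \textit{strongly generates} $V$ if the monomials span $V$. A regular $V$ has a finite strong generating set, by induction on weight from $C_2$-cofiniteness.

\begin{propo}\label{closure}
Let $M$ be the $\cO$-span of the monomials in $S$. If $s_js'\in M$ for all $s,s'\in S$ and $j\geq0$, then $M$ is closed under all products.
\end{propo}
\begin{proof}
We show that $a_nb\in M$ for monomials $a,b$ and all $n$, by induction on $\wt a+\wt b$. The case $a=\one$ is trivial. Suppose $a=s\in S$. We may assume $n\geq0$ and $b=s'_{-m}b'$. Then
\[
 s_nb=s'_{-m}s_nb'+\sum_{j\geq0}\binom nj(s_js')_{n-m-j}b',
\]
and the inductive hypothesis applies to $(s,b')$ and $(s_js',b')$. In general, write $a=s_{-m}a'$. The iterate formula expresses $a_nb$ as an integral combination of the vectors $s_{-m-j}a'_{n+j}b$ and $a'_{n-m-j}s_jb$ with $j\geq0$. We have $s_jb\in M$ by the first case, and the inductive hypothesis applies to $(a',b)$ and $(a',s_jb)$.
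\end{proof}

\begin{propo}\label{moduleform}
Let $M\subset V$ be a graded vertex $\cO$-subalgebra which spans $V$, and let $W$ be an irreducible $V$-module. Suppose $U$ is an $\cO$-form of $W(0)$ stable under $o(M)$. Then the $\cO$-span $W_\cO$ of the vectors $a_nu$, for $a\in M$ and $u\in U$, is an $M$-stable $\cO$-form of the graded space $W$.
\end{propo}
\begin{proof}
By Proposition 4.5.7 of \cite{LL}, each $a_mb_nw$ is an integral combination of vectors $(a_ib)_jw$. Hence $W_\cO$ is $M$-stable, and it spans $W$ by irreducibility. It is graded, with lowest component $U$.

The same fact shows that any nonzero homogeneous vector of $W$ is sent to a nonzero vector of $W(0)$ by a mode of a homogeneous element of $M$. So for each weight space $W(n)$, finitely many such modes give an injection $W(n)\rightarrow W(0)^r$ carrying $W_\cO\cap W(n)$ into $U^r$. Since $\cO$ is Noetherian and $\C$ is flat over $\cO$, the module $W_\cO\cap W(n)$ is finitely generated and its complexification injects into $W(n)$.
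\end{proof}

\section{Integral forms in algebras defined over a number field}

In this section $V$ is a strongly finitely generated vertex operator algebra of CFT type with $\omega\neq0$. We assume that $V$ has a form $V_K$ over a number field $K$ with $\omega\in V_K$, and we fix a finite group $G$ of automorphisms preserving $V_K$. We also fix a finite, possibly empty, family of irreducible modules $W^i$ with lowest weights $h_i$, such that each $W^i(0)$ has a $K$-form stable under $o(V_K)$.

\begin{theo}\label{integral}
Let $k\in K$. There exist an $\cO_K$-form of $V$ containing $k\omega$ and compatible $\cO_K$-forms of the $W^i$ if and only if $k$, $k^2c/2$ and all $kh_i$ are algebraic integers. The form of $V$ can then be chosen inside $V_K$ and invariant under $G$ and all $L(1)^n/n!$.
\end{theo}
\begin{proof}
Suppose the forms exist. The operators $kL(0)$ and $k^2c/2$ are modes of $k\omega$ and of $(k\omega)_3(k\omega)$, so they preserve the forms of all weight spaces. Their eigenvalues are therefore algebraic integers. The eigenvalues of $kL(0)$ include the $kh_i$, and also $2k$ and $3k$ because $\omega$ and $T\omega$ are nonzero.

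Conversely, choose a finite $G$-stable strong generating set $S_0\subset V_K$. Its monomials span $V_K$ over $K$. For a positive integer $\lambda$, put
\[
 S=\{k\omega\}\cup\{\lambda^{\wt s}s\mid s\in S_0\},
\]
and let $M$ be the $\cO_K$-span of the monomials in $S$. It is stable under $G$ and all $T^n/n!$, and it is an $\cO_K$-form of the graded space $V$.

Fix $v\in V_K$, homogeneous of weight less than an integer $w$. In any monomial occurring in $v$, the weights of the generators add up to at most $w-1$. Thus $\lambda^wv\in M$ for all sufficiently divisible $\lambda$. We apply this to the finitely many nonzero vectors
\[
 s_js'\quad(j\geq0,\ w=\wt s+\wt s'),\qquad
 L(j)s,\ \ \frac{L(1)^j}{j!}s\quad(j\geq1,\ w=\wt s),
\]
where $s,s'\in S_0$. Together with skew-symmetry, the Virasoro relations and the integrality of $k$ and $k^2c/2$, this gives the hypothesis of Proposition \ref{closure}. So $M$ is an $\cO_K$-form of the algebra $V$.

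As in Section 6 of \cite{M1}, we now use the formula
\[
 e^{yL(1)}Y(a,x)e^{-yL(1)}=Y\left(e^{y(1-xy)L(1)}(1-xy)^{-2L(0)}a,\frac{x}{1-xy}\right)
\]
of \cite{FHL}. It shows that the $a\in M$ with $e^{yL(1)}a\in M[y]$ form a subalgebra. This subalgebra contains $S$, so it equals $M$.

Finally, choose an $\cO_K$-form $U^i$ inside the given $K$-form of $W^i(0)$. For sufficiently divisible $\lambda$ it is stable under $o(S)$. On $W^i(0)$ we have Zhu's relations \cite{Z}
\[
 o\left(\Res_x x^{-m}(1+x)^{\wt s}Y(s,x)b\right)=\delta_{m,1}\,o(s)o(b)\qquad(m\geq1).
\]
For $s\in S$ and a monomial $b$, the residue is $s_{-m}b$ plus elements of $M$ of smaller weight. By induction on weight, $U^i$ is stable under $o(M)$, and Proposition \ref{moduleform} applies.
\end{proof}

\begin{rema}
For $K=\Q$ the conditions on the algebra are $k\in\Z$ and $k^2c\in2\Z$, as in Proposition 5.1 and Theorem 5.2 of \cite{M1}. Theorem \ref{integral} needs neither an initial integral form nor lowest weight generators. It applies, for instance, to affine algebras at every noncritical rational level. On the other hand, it does not assert that a prescribed integral form can be enlarged, and it does not cover indefinite lattices.
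\end{rema}

\section{Deformations and cocycles in genus zero}

In this section and the next, $V$ is regular and $\tV$ is a \textit{first-order deformation} of $V$ (see \cite{Hu}, \cite{LQ}). This means that $\tV$ is a graded vertex algebra over $\C[\epsilon]$, $\epsilon^2=0$, with free weight spaces and with $\tV/\epsilon\tV=V$. We do not assume that $\tV$ has a conformal vector. We regard $\tV$ as a vertex algebra over $\C$ and $V$ as a $\tV$-module. Unmarked tensor products and duals are over $\C$.

The deformation is \textit{trivial} if some graded vertex $\C$-subalgebra of $\tV$ maps isomorphically onto $V$, so that $\tV\cong\C[\epsilon]\otimes V$. To prove triviality it suffices to find a weight-preserving derivation
\begin{equation}\label{goal}
 D:\tV\rightarrow V\qquad\text{with}\qquad D(\epsilon\one)=\one.
\end{equation}
Indeed, $D(\epsilon a)$ is then the image of $a$ in $V$, so $\ker D$ is the required subalgebra.

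We begin by lifting $\omega$. The argument with $A(V)$ in the next proof is Han's (\cite{Ha}, Lemma 5.1).

\begin{lemma}\label{unique}
Let $u\in V_n$, $n\geq2$, satisfy $u_0=0$. Then $u\in TV$. If moreover $n=2$ and $u_1=0$, then $u=0$.
\end{lemma}
\begin{proof}
Skew-symmetry gives $0=u_0\omega=T\big((n-1)u+Tw\big)$ for some $w\in V_{n-1}$. Since $T$ is injective in positive weight, $u\in TV$.

In the second case, $u=Th$ with $h\in V_1$ and $h_0=-u_1=0$. Since $h[0]=h_0=0$, the commutator formula shows that $h[1]=\Res_x\log(1+x)Y(h,x)$ is a derivation of $Y[\cdot,z]$. It induces a derivation of the semisimple algebra $A(V)$, which must be inner. As $\chi$ is a character of $A(V)$, we get $\chi(h[1]a)=0$ for all $a$. For $a\in V_m$ with $m>0$, this says $\chi(h_ma)=0$. Hence $\chi(Y(h,x)a)=0$ for all $a$, and $\chi(Y(a,x)h)=0$ by skew-symmetry. The ideal generated by $h$ is therefore proper, so $h=0$.
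\end{proof}

\begin{lemma}\label{lift}
There is a lift $\tom\in\tV_2$ of $\omega$ such that $\tom_0=T$ and $\tom_1=H+\epsilon d$ for a weight-preserving derivation $d$ of $V$. Its modes satisfy the Virasoro relations with some central charge $\widetilde c\in\C[\epsilon]$.
\end{lemma}
\begin{proof}
For any lift, $\tom_0-T=\epsilon d'$, where $d'$ is a derivation of $V$ raising weights by $1$. The vector $u=d'\omega$ satisfies $u_0=[d',T]=0$ and $u_1=[d',H]=-d'$. By Lemma \ref{unique}, $u=Tw$ with $w\in V_2$, so $d'=w_0$. Replacing $\tom$ by $\tom-\epsilon w$ gives $\tom_0=T$.

The commutator formula now shows that $\tom_1-H=\epsilon d$ is a derivation. Since $(d\omega)_0=(d\omega)_1=0$, Lemma \ref{unique} gives $d\omega=0$, so $\tom_1\tom=2\tom$. Finally $\tom_3\tom\in\C[\epsilon]\one$, and skew-symmetry gives $\tom_2\tom=0$.
\end{proof}

Next we present $\tV$ as a quotient of an algebra with a Poincar\'e--Birkhoff--Witt basis. We use Lie conformal algebras and their enveloping vertex algebras as in \cite{K}. Suppose $\cL=\C[T]\otimes\cL^0$ is a Lie conformal algebra which is free over $\C[T]$. Its negative modes form a Lie algebra $\mathfrak g_-\cong\cL^0\otimes x^{-1}\C[x^{-1}]$, and its enveloping vertex algebra is the free $U(\mathfrak g_-)$-module on $\one$.

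\begin{lemma}\label{cover}
There is a nonnegatively graded Lie conformal algebra $\cL$, free over $\C[T]$, whose enveloping vertex algebra $F$ has a graded surjection $\pi:F\rightarrow\tV$. Moreover, there is $\Omega\in F_2$ with $\pi\Omega=\tom$ and $\Omega_0=T$, such that $\nu=\Omega_1-H$ is a locally nilpotent derivation of $F$.
\end{lemma}
\begin{proof}
Let $\cP=\C[y_0,y_1,\ldots]$, with $\wt y_j=j$, be the commutative subalgebra of the $\beta\gamma$ system generated by its field of weight zero. For $m\geq-1$, the Virasoro operator $L(m)$ acts on $\cP$ as the ring derivation $y_j\mapsto(j-m)y_{j-m}$, where $y_j=0$ for $j<0$. Let $\cP_+$ be the ideal $(y_0,y_1,\ldots)$. Then $\tV\otimes\cP_+$ is a Lie conformal algebra. The sum of $\tom$ and the conformal vector of the $\beta\gamma$ system acts on it by conformal derivations.

The element $\kappa=\widetilde c\,\one\otimes y_0$ is central in $\tV\otimes\cP_+$. Set $\cL=\C[T]\Omega\oplus(\tV\otimes\cP_+)$. Let $\Omega$ act on the second summand as just described, so that $[\Omega_\lambda\kappa]=T\kappa$, and define
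\begin{equation}\label{gf}
 [\Omega_\lambda\Omega]=(T+2\lambda)\Omega+\tfrac1{24}\lambda(\lambda+T)(2\lambda+T)\kappa.
\end{equation}
The last term is the standard lift of the Gelfand--Fuks cocycle to one-forms. It is skew-symmetric. Since $\kappa$ is central in the second summand, only the Jacobi identity for three copies of $\Omega$ needs checking. With $\psi(r,s)=rs(s-r)$, this is the polynomial identity
\[
 \sum_{\text{cyclic}}\big((s-t)\psi(r,s+t)-(r+s+t)\psi(s,t)\big)=0.
\]

The operator $T$ is injective on $\cP_+$. Looking at the component of highest $\cP$-weight, we see that it is injective on $\tV\otimes\cP_+$. Thus $\cL$ is graded, bounded below and torsion-free over $\C[T]$, hence free on a graded subspace.

The ring homomorphism $\cP\rightarrow\C$ with $y_j\mapsto\delta_{j,0}$ kills $L(m)\cP$ for all $m\geq-1$. Together with $\Omega\mapsto\tom$, it gives a surjection $\cL\rightarrow\tV$ of Lie conformal algebras, and this extends to $\pi$. The derivations $\Omega_0$ and $T$ agree on $\cL$, hence on $F$, and it follows that $\nu$ is a derivation. We have $\nu\Omega=T^2\kappa/24$ and $\nu=\epsilon d\otimes1$ on $\tV\otimes\cP_+$. So $\nu^2\cL=0$, and $\nu$ is locally nilpotent.
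\end{proof}

We write
\[
 J=\ker(F\rightarrow\tV)\ \subset\ I=\ker(F\rightarrow V).
\]
Functions on $\tV$ or $V$ are pulled back to $F$ without change of notation.

We now define cocycles. For a Laurent series $f$, set $a(f)=\Res_xf(x)Y(a,x)$ and $\partial(a\otimes f\otimes v)=a(f)v$. A series $\Phi\in\C[[x_1,x_2]][x_1^{-1},x_2^{-1},(x_1-x_2)^{-1}]$ has three Laurent expansions at $s=0$:
\[
 \Phi(x+s,x)=\sum_j\Phi^0_j(x)s^j,\qquad \Phi(x,s)=\sum_j\Phi^1_j(x)s^j,\qquad \Phi(s,x)=\sum_j\Phi^2_j(x)s^j.
\]
Consider the finite sums
\begin{align}
 \cT(a,f,v)&=Ta\otimes f\otimes v+a\otimes f'\otimes v,\label{relT}\\
 \cJ(a,b,\Phi,v)&=\sum_j\left(a_jb\otimes\Phi^0_j\otimes v-a\otimes\Phi^1_j\otimes b_jv+b\otimes\Phi^2_j\otimes a_jv\right).\label{relJ}
\end{align}
The derivative property and the Jacobi identity say that $\partial$ annihilates them.

Let $t$ be either $x^{-1}$ or $x^{-2}(1+x)$, and put $\fm^n=t^n\C[x^{-1}]$. The elements of $\fm^n$ vanish to order at least $n$ at $\infty$, and in the second case also at $-1$.

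\begin{defi}\label{cocycle}
A $t$-cocycle is a linear functional $\gamma$ on $\bigoplus_m\tV_m\otimes\fm^{n+m}\otimes V$, for some $n\geq2$, which for homogeneous $a,b$ annihilates $\cT(a,f,v)$ whenever $f\in\fm^{n+1+\wt a}$, and annihilates $\cJ(a,b,\Phi,v)$ whenever
\begin{equation}\label{phis}
 \Phi=\frac{g(x_1)h(x_2)}{(x_1-x_2)^i},\qquad i\in\{0,1\},\quad g\in\fm^{n+\wt a},\quad h\in\fm^{n+\wt b}.
\end{equation}
\end{defi}

These tensors lie in the domain of $\gamma$ because differentiation lowers orders of vanishing by at most one. We write $\gamma(a,f,v)$ for $\gamma(a\otimes f\otimes v)$. We say that a statement about $a,f,v$ holds \textit{for deep $f$} if for each $a$ there is an $m$, independent of $v$, such that it holds for all $f\in\fm^m$.

\begin{lemma}\label{primitive}
For any $t$-cocycle $\gamma$ there is $\beta\in F^*$ such that $\gamma(a,f,v)=\beta(a(f)v)$ for $a,v\in F$ and deep $f$.
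\end{lemma}
\begin{proof}
The modes $a(f)$ with $a\in\cL_m$ and $f\in\fm^{n+m}$ span a Lie subalgebra $\mathfrak n=\bigoplus_m\cL^0_m\otimes\fm^{n+m}$ of $\mathfrak g_-$. By the relations $\cT$, the cocycle defines a bilinear map $\gamma:\mathfrak n\times F\rightarrow\C$. The relations $\cJ$ with $i=0$ say that $\xi\cdot(v,s)=(\xi v,\gamma(\xi,v))$ makes $F\oplus\C$ an $\mathfrak n$-module. Since $F$ is free over $U(\mathfrak n)$, the projection onto $F$ has a module section $v\mapsto(v,\beta(v))$. This proves the assertion for $a\in\cL$.

The difference $\gamma-\beta\partial$ annihilates the relations $\cJ$ formed in $F$. Take $i=1$ in (\ref{phis}). Then $\cJ(\one,\one,\Phi,v)=-\one\otimes gh\otimes v$, so the assertion holds for $\one$. Let $F^{(r)}$ be the span of products of at most $r$ negative modes of $\cL$ applied to $\one$, and suppose the assertion holds on $F^{(r)}$. For $a\in\cL$ and $b\in F^{(r)}$, the tensor $\cJ(a,b,\Phi,v)$ is $a_{-1}b\otimes gh\otimes v$ plus terms whose first factor is $a$, $b$, or one of the finitely many $a_jb\in F^{(r)}$ with $j\geq0$. The second factors of these terms are multiples of $g$ or $h$ in $\C[x^{-1}]$. Taking $g$ and $h$ deep proves the assertion for $a_{-1}b$, and hence on $F^{(r+1)}$.
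\end{proof}

Call a pair $(a,v)\in F\times F$ \textit{admissible} if $a\in J$ or $v\in I$; then all $a_nv$ lie in $I$. Define
\begin{align*}
 \cD&=\{\psi\in F^*\mid\psi(a(f)v)=0\text{ for all pairs $(a,v)$ and deep $f$}\},\\
 \cE&=\{\phi\in I^*\mid\phi(a(f)v)=0\text{ for admissible pairs $(a,v)$ and deep $f$}\},
\end{align*}
and let $X$ be the cokernel of the restriction map $\cD\rightarrow\cE$. The functional in Lemma \ref{primitive} satisfies $\beta|_I\in\cE$, so a cocycle gives an element of $X$. This is analogous to Hopf's formula in group homology. We will show that $\tV$ acts on $X$, which allows us to apply regularity.

First let $t=x^{-1}$. By a \textit{right module} we mean a space with operators $\phi\mapsto\phi a_n$, such that $\phi a_n=0$ for $n$ sufficiently negative, which satisfy the vacuum and Jacobi identities as operators acting on the right. The formula for contragredient vertex operators turns a right $V$-module into a weak $V$-module with the same $L(0)$ (see the proof of Theorem 5.2.1 in \cite{FHL}, and \cite{Li2}). Thus $L(0)$ is locally finite on every right $V$-module. In particular, as in \cite{Li1},
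\begin{equation}\label{smooth}
 \{\psi\in V^*\mid\text{for each $a$, }\psi\circ a_{-m}=0\text{ for }m\gg0\}=V',
\end{equation}
where $V'=\bigoplus_nV_n^*$, because the left side is a right module.

\begin{propo}\label{cusp}
If $t=x^{-1}$ and $\gamma$ is a $t$-cocycle, there is $\beta_0\in V^*$ such that $\gamma(a,f,v)=\beta_0(a(f)v)$ for deep $f$.
\end{propo}
\begin{proof}
We use the commutator formula
\[
 a_nb_{-m}v=b_{-m}a_nv+\sum_{j\geq0}\binom nj(a_jb)_{n-m-j}v.
\]
It shows that $\cD$ and $\cE$ are right $F$-modules under $\phi\mapsto\phi\circ a_n$. It also shows that for $a\in J$ and $\phi\in\cE$, the functional $\phi\circ a_n$, which is defined on all of $F$, lies in $\cD$. Hence $X$ is a right $\tV$-module. Both $\epsilon X$ and $X/\epsilon X$ are right $V$-modules, so $\Omega_1$ is locally finite on $X$.

Take $\beta$ from Lemma \ref{primitive}. There are a nonzero polynomial $p$ and $\psi\in\cD$ such that $\beta\circ p(\Omega_1)=\psi$ on $I$. For $n$ larger than some $n_0$, the operator $p(\Omega_1)=p(n+\nu)$ on $F_n$ has an inverse which is a power series in $\nu$, and this inverse preserves $I\cap F_n$. Define $\psi_1\in F^*$ to be $\psi\circ p(\Omega_1)^{-1}$ in weights greater than $n_0$, and $\beta$ in the other weights. Then $\psi_1=\beta$ on $I$.

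For homogeneous $a$, the space $\sum_j(\nu^ja)_{-m}F$ is graded and $\nu$-stable, and only finitely many $\nu^ja$ are nonzero. For large $m$ this space lies in weights greater than $n_0$ and is killed by $\psi$, hence by $\psi_1$. Therefore $\psi_1\in\cD$, and $\beta_0=\beta-\psi_1$ has the required property.
\end{proof}

For the rest of this section let $t=x^{-2}(1+x)$. The condition defining $\cE$ says that for each $a$ there is an $m$ such that
\begin{equation}\label{ratl}
 t^m\phi(Y(a,x)v)\in\C[x^{-1}]
\end{equation}
whenever $(a,v)$ is admissible. For such pairs, define $(Y^\sharp(a,y)\phi)(v)$ to be the Laurent expansion of the rational function $\phi(Y(a,x)v)$ at $x=-1+y$. We write $Y^\sharp(a,y)\phi=\sum_n(a_n\phi)y^{-n-1}$. Thus $a_n\phi$ is a functional on $I$, and on all of $F$ if $a\in J$; it vanishes for large $n$. We make the same definition on $\cD$, using all pairs. On $\cD$ this is Li's construction of the regular representation \cite{Li2}.

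\begin{lemma}\label{regrep}
The operators $Y^\sharp$ make $\cD$ and $\cE$ weak $F$-modules, and restriction is a module map. For $r\in J$, the operators $r_n$ map $\cE$ to $\cD$. These maps satisfy $r_n(\psi|_I)=r_n\psi$ for $\psi\in\cD$, the formula $(Tr)_n=-nr_{n-1}$, and the Jacobi identity with the modes of any $a\in F$. In particular, $X$ is a weak $\tV$-module.
\end{lemma}
\begin{proof}
Let $\phi\in\cE$, and suppose that $a\in J$, or $b\in J$, or $v\in I$. Choose a locality order $l$ for $a$ and $b$. The series $(x_1-x_2)^l\phi(Y(a,x_1)Y(b,x_2)v)$ is unchanged when the two vertex operators are interchanged. So it is lower truncated in both variables, and (\ref{ratl}) applies in each variable. It follows that $\phi(Y(a,x_1)Y(b,x_2)v)$, $\phi(Y(b,x_2)Y(a,x_1)v)$ and $\phi(Y(Y(a,x_1-x_2)b,x_2)v)$ are the three usual expansions of one rational function
\[
 \Psi(x_1,x_2)=\frac{p(x_1^{-1},x_2^{-1})}{(x_1-x_2)^l\,t(x_1)^m\,t(x_2)^m},
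\]
where $p$ is a polynomial and $l,m$ do not depend on $v$.

The point $(0,-1)$ is not on the diagonal, so the expansions at $x_1=0$ and $x_2=-1$ commute. Hence $(b_n\phi)(Y(a,x)v)$ is the coefficient of $y^{-n-1}$ in $\Psi(x,-1+y)$. This coefficient has poles only at $0,-1,\infty$, and its pole orders at $-1$ and $\infty$ are bounded independently of $v$. Thus $b_n\phi\in\cE$, and $b_n\phi\in\cD$ if $b\in J$.

The two products and the iterate of the operators $Y^\sharp$, applied to $\phi$ and evaluated at $v$, are now the three expansions of $\Psi(-1+y_1,-1+y_2)$. This gives the Jacobi identity. The same proof applies to $\cD$ with no restriction on $a,b,v$. The remaining assertions follow directly from the definition.
\end{proof}

\begin{lemma}\label{projective}
The adjoint module $\tV$ is projective among weak $\tV$-modules.
\end{lemma}
\begin{proof}
Consider an extension $0\rightarrow M\rightarrow N\rightarrow\tV\rightarrow0$, and suppose first that $\epsilon M=0$. If $\epsilon w\in M$, then $w\in\epsilon N+M$ because $\tV$ is free over $\C[\epsilon]$, and so $\epsilon w=0$. Thus $M$ embeds in the weak $V$-module $N/\epsilon N$, and regularity gives a retraction $N\rightarrow M$. In general, split $N/\epsilon M\rightarrow\tV$ first. The inverse image of the section is an extension of $\tV$ by $\epsilon M$, which splits by the first case.
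\end{proof}

\begin{propo}\label{node}
Let $t=x^{-2}(1+x)$. Suppose there is a $t$-cocycle $\gamma$ such that
\begin{equation}\label{period}
 \gamma(\epsilon\one,f,v)=\chi(v)\Res_xf(x)\log(1+x).
\end{equation}
Then there is a weight-preserving derivation as in (\ref{goal}).
\end{propo}
\begin{proof}
Let $\cD_0$ be the kernel of $\cD\rightarrow\cE$. The ideal $I$ acts trivially on it, so it is a weak $V$-module. For homogeneous $a$ and $v$, the series $\chi(Y(a,x)v)$ is a multiple of $x^{-\wt a-\wt v}$. Hence $\chi\in\cD_0$ and $a_n\chi=0$ for $n\geq0$. So $\chi$ generates a submodule $V\chi\cong V$ in which it corresponds to $\one$ (\cite{LL}, Section 4.7).

Choose $e\in F$ with $\pi e=\epsilon\one$. Then $Te\in J$, and we may define
\[
 \rho=(Te)_0:\cE\rightarrow\cD.
\]
The mode $(Te)_0$ is zero on every weak $F$-module, in particular on $F$ and $\cD$. By Lemma \ref{regrep}, $\rho$ therefore commutes with all modes and induces a module map $X\rightarrow\cD$.

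We claim that $\rho(\beta|_I)=\chi$, where $\beta$ is as in Lemma \ref{primitive}. Choose $f\in\C[x^{-1}]$ vanishing to high order at $\infty$, with $f-1$ vanishing to high order at $-1$. Then $f'$ is deep, and (\ref{period}) gives
\[
 \beta((Te)(f)v)=-\beta(e(f')v)=\chi(v)\Res_{x=0}\frac{f(x)}{1+x}=-\chi(v).
\]
By the residue theorem, the left side is also minus the residue of $\beta(Y(Te,x)v)$ at $x=-1$. This proves the claim.

The inverse image of $V\chi$ in $X$ thus maps onto $V\chi$. By Lemma \ref{projective}, the map $\tV\rightarrow V\chi$ lifts to $X$. The image of $\one$ is annihilated by $\Omega_0$, which we denote by $T$ on all weak $F$-modules. Consequently there are $\phi\in\cE$ and $\psi\in\cD$ such that
\[
 \rho\phi=\chi,\qquad T\phi=\psi|_I.
\]

For a vector $w$ in a weak $F$-module $M$, set
\[
 D_w(a)=\Res_xe^{xT}Y(a,-x)w=\sum_{n\geq0}\frac{(-1)^{n+1}}{n!}T^na_nw.
\]
This is the mode $w_0$ in the square-zero extension $F\oplus M$ (\cite{LL}, Section 4.8). So $D_w:F\rightarrow M$ is a derivation, and $D_{Tw}=0$. In particular $D_\psi(a)|_I=D_{T\phi}(a)=0$, and $D_\psi$ takes values in $\cD_0$.

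For $r\in J$, Lemma \ref{regrep} gives the following identity in $\cD$:
\begin{equation}\label{telescope}
 r_n\psi=r_nT\phi=Tr_n\phi+nr_{n-1}\phi.
\end{equation}
After this substitution, the sum defining $D_\psi(r)$ telescopes to zero. Next take $r=Te$. Since $e_n\psi=-r_{n+1}\psi/(n+1)$, equation (\ref{telescope}) gives
\[
 D_\psi(e)=\sum_{n\geq0}\frac{(-1)^n}{(n+1)!}\left(T^{n+1}r_{n+1}\phi+(n+1)T^nr_n\phi\right)=r_0\phi=\chi.
\]
Thus $D_\psi$ induces a derivation $\tV\rightarrow\cD_0$ sending $\epsilon\one$ to $\chi$. By regularity there is a module map $\cD_0\rightarrow V$ sending $\chi$ to $\one$. The weight-preserving component of the composite is the required derivation.
\end{proof}

\section{Cocycles in genus one and rigidity}

We now construct the cocycle required by Proposition \ref{node}. We first recall some facts about elliptic functions for the lattice $2\pi i(\Z+\Z\tau)$. Put $q=e^{2\pi i\tau}$ and $u=e^z$. Normalize the Eisenstein series $E_{2j}\in\C[[q]]$ by
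\begin{equation}\label{Pseries}
 P(z)=\frac{u}{u-1}-\frac12-\sum_{n\geq1}\frac{q^n}{1-q^n}(u^n-u^{-n})=\frac1z-\sum_{j\geq1}E_{2j}z^{2j-1}.
\end{equation}
The Weierstrass functions are $\zeta=P+E_2z$ and $\wp=-\zeta'$. Their Laurent coefficients lie in the polynomial ring $R=\C[E_4,E_6]$. The ring $\cA=R[\wp,\wp']\subset R((z))$ is closed under differentiation and is free over $R$ with basis $1,\wp,\wp',\wp'',\ldots$. The function
\[
 \Sigma(z_1,z_2)=\zeta(z_1-z_2)-\zeta(z_1)+\zeta(z_2)=P(z_1-z_2)-P(z_1)+P(z_2)
\]
is elliptic in each variable. If
\begin{equation}\label{ellphis}
 \Phi=g(z_1)h(z_2)\Sigma(z_1,z_2)^i,\qquad g,h\in\cA,\quad i\in\{0,1\},
\end{equation}
then Taylor's formula shows that all $\Phi^0_j$, $\Phi^1_j$ and $\Phi^2_j$ lie in $\cA$.

Let $\cT[a,f,v]$ and $\cJ[a,b,\Phi,v]$ denote (\ref{relT}) and (\ref{relJ}) with $T$ replaced by $T+H$ and the products $a_jb$ replaced by $a[j]b$. Define $Q$ to be the quotient of the $R$-module $\tV\otimes\cA\otimes V$ by these tensors, for $f\in\cA$ and $\Phi$ as in (\ref{ellphis}). There is an $R$-linear map
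\[
 \partial:Q\rightarrow R\otimes V,\qquad a\otimes f\otimes v\mapsto\Res_zf(z)Y[a,z]v.
\]
Fix $l$ such that $V_{>l}=\bigoplus_{n>l}V_n$ is contained in $C_2(V)$.

\begin{propo}\label{finite}
The composite of $\partial$ with the projection onto $R\otimes V_{>l}$ is surjective. Its kernel $Q'$ is a finitely generated $R$-module and a direct summand of $Q$.
\end{propo}
\begin{proof}
We homogenize the construction. Adjoin a variable $\hbar$, replace $T+H$ by $T+\hbar H$, and replace $Y[a,z]$ by $Y(e^{\hbar zH}a,(e^{\hbar z}-1)/\hbar)$. Give $\hbar,z,E_4,E_6$ the weights $1,-1,4,6$, and give $a\otimes f\otimes v$ the weight $\wt a+\wt f+\wt v-1$. We obtain a graded $R[\hbar]$-module $\widehat Q$, bounded below, which specializes to $Q$ at $\hbar=1$. The homogenized map $\partial$ kills the homogenized relations, since a homogeneous element which vanishes at $\hbar=1$ is zero.

Let $\overline Q$ be the specialization at $\hbar=E_4=E_6=0$, and write $x$ for $z$ there. It is the quotient of
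\[
 \tV\otimes\left(\C\oplus x^{-2}\C[x^{-1}]\right)\otimes V
\]
by the relations (\ref{relT}) and (\ref{relJ}), with $\Sigma$ replaced by $(x_1-x_2)^{-1}-x_1^{-1}+x_2^{-1}$. The image of $\partial:\overline Q\rightarrow V$ contains $C_2(V)$. By the graded Nakayama lemma, $\widehat Q\rightarrow R[\hbar]\otimes V_{>l}$ is surjective. It splits because its target is free, so its kernel commutes with specialization. By the same lemma, it remains to show that $\mathcal H=\ker(\partial:\overline Q\rightarrow V)$ is finite dimensional.

Any functional on $\mathcal H$ extends to some $\gamma\in\overline Q^*$, and $\gamma$ restricts to an $x^{-1}$-cocycle. By Proposition \ref{cusp}, after subtracting a functional $\beta_0\partial$ we may assume that
\begin{equation}\label{normalized}
 \gamma(a,f,v)=0\quad\text{for deep }f.
\end{equation}
This does not change $\gamma$ on $\mathcal H$. For fixed $a,g,b$, the relation with $\Phi=g(x_1)x_2^{-m}$ now gives $\gamma(a,g,b_{-m}v)=0$ for large $m$ and all $v$. By (\ref{smooth}), every $\gamma(a,g,\cdot)$ lies in $V'$.

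For $n>l$ we have $\tV_n\subset C_2(\tV)$. So $\tV_n$ is spanned by $T\tV_{n-1}$ and the products $a_{-1}b$ with $a,b$ of positive weight. The relations $\cT$, and the relations $\cJ$ with $g=1$ and $i=1$, express $\gamma$ on such first arguments in terms of first arguments of smaller weight. Hence $\gamma$ is determined by its values with first argument of weight at most $l$. In view of (\ref{normalized}), these values form a finitely supported sequence in $V'$. Thus $\mathcal H^*$ has at most countable dimension, and so $\mathcal H$ is finite dimensional.
\end{proof}

For a weight-preserving operator $A$ on $V$, write $\tr A=\sum_nq^n\operatorname{Tr}_{V_n}A$. Let $Z(v)=\tr o(v)$, extended $R$-linearly to $R\otimes V$. Set $\cR=\C[u,u^{-1},(u-1)^{-1}]$. By (\ref{Pseries}) we have $\cA\subset\cR[[q]]$. For $f\in\cR[[q]]$, let $f^\infty_m,f^0_m\in\C[[q]]$ be the coefficients of $u^m$ in its expansions at $u=\infty$ and $u=0$, taken separately for each power of $q$.

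The next result is a formal version of the trace function of a self-extension from \cite{EH2}.

\begin{propo}\label{trace}
There is an $R$-linear map $\theta:Q\rightarrow\C[[q]]$ such that $\theta(\epsilon\one\otimes f\otimes v)=f^\infty_0Z(v)$.
\end{propo}
\begin{proof}
For homogeneous $a$, let $a\{m\}=a_{\wt a-1+m}$, which lowers weights by $m$, and extend linearly in $a$. For $\psi\in\cR$, the Jacobi identity in $\tV$ or $V$ reads
\begin{equation}\label{modejacobi}
 \big(\Res_z\psi(e^z)Y[a,z]b\big)\{k\}=\sum_{m+n=k}\big(\psi^\infty_m\,a\{m\}b\{n\}-\psi^0_m\,b\{n\}a\{m\}\big).
\end{equation}
Indeed, for $\psi=u^r(u-1)^s$ this is its usual component form.

Identify $\tV$ with $V\oplus\epsilon V$ as a graded $\C[\epsilon]$-module. For $a,b\in\tV$ and $v\in V$, write
\[
 a\{m\}=A_m+\epsilon\dot A_m,\qquad b\{n\}=B_n+\epsilon\dot B_n,\qquad v\{k\}=C_k,
\]
with all capital letters denoting operators on $V$. Define
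\[
 \theta(a\otimes f\otimes v)=\sum_mf^\infty_m\tr(\dot A_mC_{-m}).
\]
This converges $q$-adically: $f^\infty_m$ is divisible by $q^m$ for $m>0$, and the trace is divisible by $q^{-m}$ for $m<0$. It has the stated value for $a=\epsilon\one$. It kills $\cT[a,f,v]$ because $((T+H)a)\{m\}=-m\,a\{m\}$.

Now let $\Phi$ be as in (\ref{ellphis}), and put $u_i=e^{z_i}$. Each coefficient of its $q$-expansion is a rational function with poles only at $u_i=0,1,\infty$ and $u_1=u_2$. Let $\Phi^{12*}_{m,n}$, $\Phi^{21*}_{m,n}$ and $\Phi^{1*2}_{m,n}$ be the coefficients of $u_1^mu_2^n$ in the expansions of $\Phi$ for
\[
 |u_1|>|u_2|>1,\qquad |u_2|>|u_1|>1,\qquad |u_1|>1>|u_2|,
\]
respectively. The $q$-expansion converges on the parts of these regions where all ratios among $|u_1|,|u_2|,1$ are less than $|q|^{-1}$. The map $u_2\mapsto qu_2$ carries the second of these parts onto the third, so ellipticity gives
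\begin{equation}\label{shift}
 \Phi^{21*}_{m,n}=q^n\Phi^{1*2}_{m,n}.
\end{equation}

Expanding at $u_2=\infty$ with $u_1/u_2$ fixed, write $\Phi=\sum_k\psi_k(u_1/u_2)u_2^k$ with $\psi_k\in\cR[[q]]$. Then $(\Phi^0_j)^\infty_k$ is the coefficient of $s^j$ in $\psi_k(e^s)$. Taking the coefficient of $\epsilon$ in (\ref{modejacobi}) for each $\psi_k$, we obtain
\begin{align}
 \sum_j\theta(a[j]b\otimes\Phi^0_j\otimes v)
 ={}&\sum_{m,n}\Phi^{12*}_{m,n}\tr\big((\dot A_mB_n+A_m\dot B_n)C_{-m-n}\big)\nonumber\\
 &-\sum_{m,n}\Phi^{21*}_{m,n}\tr\big((B_n\dot A_m+\dot B_nA_m)C_{-m-n}\big).\label{four}
\end{align}
Each sum here and below is finite at every power of $q$. For example, for a fixed $q$-coefficient of $\Phi$, the first expansion has $m$ and $m+n$ bounded above. On a fixed $V_r$, the corresponding operator vanishes unless $m\geq-r$ and $m+n\geq-r$.

Cyclicity of the trace gives $\tr(B_n\dot A_mC_{-m-n})=q^{-n}\tr(\dot A_mC_{-m-n}B_n)$. By (\ref{shift}), the terms of (\ref{four}) containing $\dot A_m$ therefore add up to
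\[
 \sum_m\tr\Big(\dot A_m\sum_n\big(\Phi^{12*}_{m,n}B_nC_{-m-n}-\Phi^{1*2}_{m,n}C_{-m-n}B_n\big)\Big).
\]
Apply (\ref{modejacobi}) to $b$ and $v$ in $V$, taking for $\psi(u_2)$ the coefficient of $u_1^m$ in the expansion of $\Phi$ at $u_1=\infty$. The last expression becomes $\sum_j\theta(a\otimes\Phi^1_j\otimes b[j]v)$. Interchanging the two variables, the terms containing $\dot B_n$ add up to $-\sum_j\theta(b\otimes\Phi^2_j\otimes a[j]v)$. Thus $\theta$ kills $\cJ[a,b,\Phi,v]$.
\end{proof}

We use the following consequences of regularity, proved in \cite{Z} and \cite{DLM2}. There are finitely many irreducible modules $W$, and their lowest weights and $c$ are rational. The functions $Z_W(v,\tau)=\operatorname{Tr}_Wo(v)q^{L(0)-c/24}$ are holomorphic on the upper half-plane. Finally, there is a grading $V=\bigoplus_kV_{[k]}$ such that for $v\in V_{[k]}$, each $\tau^{-k}Z_W(v,-1/\tau)$ is a linear combination of the functions $Z_{W_1}(v,\tau)$ with $W_1$ irreducible.

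\begin{lemma}\label{modular}
If $\xi,\eta\in R\otimes V$ and $Z(\xi)=E_2Z(\eta)$, then $Z(\eta)=0$.
\end{lemma}
\begin{proof}
Let $\mathcal M_k$ be the span of the functions $rZ_W(v,\tau)$, with $v\in V_{[j]}$ and $r\in R$ of weight $k-j$. It is stable under the invertible operation $f\mapsto f^S=\tau^{-k}f(-1/\tau)$. All these functions have a common positive integer period. If a Laurent polynomial in $\tau$ whose coefficients have this period vanishes, then each coefficient vanishes.

Multiplying the hypothesis by $q^{-c/24}$ gives a finite relation $\sum_k(f_k-E_2g_k)=0$, with $f_k\in\mathcal M_k$, $g_k\in\mathcal M_{k-2}$ and $\sum_kg_k=q^{-c/24}Z(\eta)$. Since $E_2(-1/\tau)=\tau^2E_2(\tau)-\tau/2\pi i$, substituting $-1/\tau$ for $\tau$ gives
\[
 \sum_k\left(\tau^k(f_k^S-E_2g_k^S)+\frac{\tau^{k-1}}{2\pi i}g_k^S\right)=0.
\]
Suppose $k$ is the largest index with $(f_k,g_k)\neq(0,0)$. Then $f_k^S-E_2g_k^S=0$. Making the same substitution in this single relation shows that $(g_k^S)^S=0$ and $(f_k^S)^S=0$, a contradiction. So all $g_k$ vanish.
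\end{proof}

\begin{theo}\label{rigid}
Every first-order deformation $\tV$ of a regular vertex operator algebra $V$ admits a weight-preserving derivation as in (\ref{goal}), and is therefore trivial.
\end{theo}
\begin{proof}
Define $\iota:\cA\otimes V\rightarrow Q$ by $f\otimes v\mapsto\epsilon\one\otimes f\otimes v$. Its image lies in $Q'$ because $\epsilon$ acts as zero on $V$. Write an element of $\cA\otimes V$ as $\xi+\wp\eta+\wp'\eta_1+\cdots$, with coefficients in $R\otimes V$. By (\ref{Pseries}),
\begin{equation}\label{wp}
 \wp+E_2=\frac{u}{(u-1)^2}+\sum_{n\geq1}\frac{nq^n}{1-q^n}(u^n+u^{-n}).
\end{equation}
So $\theta\iota$ sends this element to $Z(\xi)-E_2Z(\eta)$, while the map $f\otimes v\mapsto Z(v)\Res_zzf(z)$ sends it to $Z(\eta)$. By Lemma \ref{modular}, the latter map vanishes on $\ker\iota$. It therefore defines an $R$-linear map from the image of $\iota$ to $\C[[q]]$.

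The field $\C((q))$ is a vector space over the fraction field of $R$, so it is an injective $R$-module. Extend our map to $Q'\rightarrow\C((q))$, and then by zero on a complement of $Q'$ in $Q$. By Proposition \ref{finite}, the poles of the extension have bounded order. Thus for some $N\geq0$ we have an $R$-linear map
\begin{equation}\label{Gamma}
 \Gamma:Q\rightarrow q^{-N}\C[[q]],\qquad\Gamma(\epsilon\one\otimes f\otimes v)=Z(v)\Res_zzf(z).
\end{equation}

Let $S=\C[q]/(q^{N+1})$ and $\cA_S=S\otimes_R\cA$. The basis elements of $\cA$ have distinct pole orders and constant leading coefficients, so $\cA_S$ embeds in $S((z))$. The map $q^N\Gamma$ induces an $S$-linear map $\tV\otimes\cA_S\otimes V\rightarrow S$. Let $\gamma$ be its coefficient of $q^N$. Then $\gamma$ kills the relations defining $Q$, with $f,g,h$ now in $\cA_S$.

Let $\mathfrak a\subset\cR$ consist of the functions vanishing to order greater than $N$ at both $0$ and $\infty$. We claim that $\mathfrak a\subset\cA_S$. Comparing poles at $u=1$, we can write any $f\in\mathfrak a$ as $p(d/dz)\big(u/(u-1)^2\big)$ for a polynomial $p$. The vanishing conditions say that $p(\pm n)=0$ for $1\leq n\leq N$. By (\ref{wp}), $f$ is then congruent to $p(d/dz)(\wp+E_2)$ modulo $q^{N+1}$, which proves the claim. The constant term of $Z(v)$ is $\chi(v)$, so (\ref{Gamma}) gives
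\begin{equation}\label{cylperiod}
 \gamma(\epsilon\one,f,v)=\chi(v)\Res_zzf(e^z)\qquad(f\in\mathfrak a).
\end{equation}

By (\ref{Pseries}), $\Sigma$ is congruent modulo $q^{N+1}$ to $u_1/(u_1-u_2)$ plus an $S$-linear combination of products $f_1(u_1)f_2(u_2)$, where the $f_i\in\cR$ have poles of order at most $N$ at $0$ and $\infty$. Hence $\gamma$ kills $\cJ[a,b,\Phi,v]$ for
\begin{equation}\label{cylphis}
 \Phi=g(u_1)h(u_2)\left(\frac{u_1}{u_1-u_2}\right)^i,\qquad i\in\{0,1\},
\end{equation}
whenever $g,h\in\cR$ vanish to order greater than $2N$ at $0$ and $\infty$.

It remains to pass to the coordinate $x=u-1$. For homogeneous $a$, make the identification
\[
 a\otimes f(e^z)\otimes v\ \longleftrightarrow\ a\otimes(1+x)^{\wt a-1}f(1+x)\otimes v.
\]
It takes $\cT[a,f,v]$ to $\cT(a,u^{\wt a}f,v)$. It takes $\cJ[a,b,\Phi,v]$ to $\cJ(a,b,\Psi,v)$, where $\Psi=u_1^{\wt a-1}u_2^{\wt b-1}\Phi$. For the last two terms of (\ref{relJ}) this is change of variable in a residue. For the first term it is the identity
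\[
 u_2^{H-1}\Res_s\Phi(u_2e^s,u_2)Y[a,s]b=\Res_{u_1=u_2}\Psi(u_1,u_2)Y(a,u_1-u_2)b,
\]
in which $\Phi$ and $\Psi$ are written as functions of $u_1,u_2$. This identity follows from $u^HY(a,x)u^{-H}=Y(u^Ha,ux)$.

Take $t=x^{-2}(1+x)$ and $n=2N+2$. If $g\in\fm^{n+\wt a}$ and $i\in\{0,1\}$, then $u^{1-i-\wt a}g$ vanishes to order at least $n-1$ at $u=0$ and $u=\infty$. So the domain in Definition \ref{cocycle} corresponds to a subspace of $\tV\otimes\mathfrak a\otimes V$, and each function (\ref{phis}) corresponds to a function (\ref{cylphis}). Thus $\gamma$ is a $t$-cocycle, and (\ref{cylperiod}) becomes (\ref{period}). Proposition \ref{node} completes the proof.
\end{proof}

\section{Integral forms in regular vertex operator algebras}

It is a classical principle that infinitesimally rigid algebraic structures are defined over number fields. Since $V$ is infinite dimensional, we apply the usual argument to a truncation.

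\begin{theo}\label{numberfield}
Let $V$ be regular and let $G$ be a finite group of automorphisms of $V$. Then $V$ has a $G$-invariant form over a number field which contains $\omega$.
\end{theo}
\begin{proof}
Choose $N\geq2$ such that $V$ is strongly generated in weights at most $N$, and choose a homogeneous basis of $V_{\leq2N}$. Record the coordinates of $\one$ and $\omega$, the matrices of the elements of $G$, and the structure constants of all products whose arguments and values lie in $V_{\leq2N}$. These numbers form a point $\xi$ of a finite-dimensional affine space. The connected group $\mathcal G=\prod_{n\leq2N}GL(V_n)$ acts on this space by change of basis, and the action is defined over $\Q$.

Let $\delta$ be a derivation of the field $\C$. Extending scalars along $\lambda\mapsto\lambda+\epsilon\delta(\lambda)$ gives a first-order deformation $\tV$ of $V$. It has an action of $G$ and a vector $\tom=1\otimes\omega$ with $\tom_0=T$ and $\tom_1=H$. In the induced basis its constants are $\xi+\epsilon\delta(\xi)$.

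Take $D$ from Theorem \ref{rigid} and average it over $G$. Since $D$ commutes with $T$ and $H$, we have $(D\tom)_0=(D\tom)_1=0$, so $D\tom=0$ by Lemma \ref{unique}. Thus $\ker D$ is a $G$-stable copy of $V$ containing $\tom$. In the basis lifted to $\ker D$, the constants of $\tV$ are $\xi$. Therefore $\delta(\xi)$ is tangent to the orbit $\mathcal G\xi$.

Let $\mathcal Y$ be the smallest closed subvariety defined over $\overline\Q$ which contains $\xi$. It is irreducible, and $\xi$ is a generic point of it over $\overline\Q$. Every derivation $\overline\Q(\xi)\rightarrow\C$ extends to $\C$, so the tangent space of $\mathcal Y$ at $\xi$ consists of the vectors $\delta(\xi)$. The differential of the action map on $\mathcal G\times\mathcal Y$ therefore has rank $\dim\mathcal G\xi$ at $(1,\xi)$. By genericity and equivariance, this is its generic rank. Hence the irreducible variety $\overline{\mathcal G\mathcal Y}$, which is defined over $\overline\Q$, has the same dimension as $\mathcal G\xi$. The orbit is open in it and so contains a $\overline\Q$-point. After a change of basis, all coordinates of $\xi$ lie in a number field $K$.

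Let $S$ be the set of basis vectors of weights $1,\ldots,N$, and let $M$ be the $K$-span of the monomials in $S$. The monomials of weight at most $2N$ have coordinates in $K$ and span $V_{\leq2N}$ over $\C$. So $M\cap V_{\leq2N}$ is the $K$-span of the basis. By Proposition \ref{closure}, $M$ is a subalgebra. It contains $\omega$ and is $G$-stable. Since $V$ is simple, Proposition \ref{moduleform} with $W=V$ and $U=K\one$ shows that $M$ is a $K$-form.
\end{proof}

We can now prove the main theorem. We exclude $\omega=0$, which occurs only for $V=\C\one$.

\begin{theo}\label{main}
Let $V$ be a rational $C_2$-cofinite vertex operator algebra of CFT type with $\omega\neq0$. Let $G$ be a finite group of automorphisms of $V$, and let $k\in\C$.
\begin{enumerate}
\item There exist a number field $K$ and an $\cO_K$-form of $V$ containing $k\omega$ if and only if $k$ and $k^2c/2$ are algebraic integers.
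\item These can be chosen so that every irreducible $V$-module has a compatible $\cO_K$-form if and only if, in addition, $kh$ is an algebraic integer for the lowest weight $h$ of each irreducible module.
\end{enumerate}
In both cases the form of $V$ can be chosen invariant under $G$ and all $L(1)^n/n!$. All the conditions hold for some positive integer $k$.
\end{theo}
\begin{proof}
Necessity follows from the first paragraph of the proof of Theorem \ref{integral}. For sufficiency, take $V_K$ from Theorem \ref{numberfield}. The formulas defining Zhu's algebra have rational coefficients, so $A(V)=\C\otimes_KA(V_K)$. Enlarge $K$ so that it contains $k$ and splits the finite-dimensional semisimple algebra $A(V_K)$. Then the lowest weight space of each of the finitely many irreducible modules has a $K$-form stable under $o(V_K)$, and Theorem \ref{integral} applies. The last assertion holds because $c$ and the lowest weights are rational.
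\end{proof}

We finish by showing that number fields cannot be avoided. The example was suggested by the role of the groups $\Z/\ell\Z\rtimes\Z/p\Z$ in \cite{MS}. Galois conjugates of vertex operator algebras also appear in \cite{Ar}.

\begin{propo}\label{example}
For every prime $p\geq5$ there is a strongly rational vertex operator algebra $U$ of central charge $p$ such that any subfield of $\C$ over which $U$ has a form contains $\cos(2\pi/p)$. In particular, $U$ has no form over $\Z$.
\end{propo}
\begin{proof}
Let $\zeta=e^{2\pi i/p}$. Choose a prime $\ell\equiv1\pmod p$ and a prime ideal $\mathfrak l$ of $\Z[\zeta]$ above $\ell$. Let $\Lambda$ be the lattice $\mathfrak l$ with the positive definite form $4\operatorname{Tr}_{\Q(\zeta)/\Q}(\lambda\bar\mu)$, and let $g$ be multiplication by $\zeta$. If $\mathfrak d$ is the different, the dual lattice is $\Lambda^\circ=(4\mathfrak d\bar{\mathfrak l})^{-1}$. So the $\ell$-part of $\Lambda^\circ/\Lambda$ is isomorphic to $\Z[\zeta]/\mathfrak l\bar{\mathfrak l}\cong\mathbb F_\ell^2$. On this space $g$ has two mutually inverse eigenvalues of order $p$. Consequently,
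\begin{equation}\label{conj}
 g\text{ is conjugate to }g^m\text{ in }O(\Lambda)\text{ only if }m\equiv\pm1\pmod p.
\end{equation}

Let $\Z\alpha$ be a lattice with $\langle\alpha,\alpha\rangle=4$. All inner products in $\Lambda\oplus\Z\alpha$ are divisible by $4$, so we may construct its lattice vertex operator algebra with the trivial cocycle. Then $g$ lifts to an automorphism of $V_\Lambda$ of order $p$ preserving the standard $\Q$-form. Let $V_\Lambda^j$ be its $\zeta^j$-eigenspace, and let $M_j\subset V_{\Z\alpha}$ be the Heisenberg module generated by $e^{j\alpha}$. For $m$ prime to $p$, set
\[
 U^{(m)}=\bigoplus_{j\in\Z}V_\Lambda^{mj}\otimes M_j.
\]
This is the fixed-point subalgebra of an automorphism of $V_{\Lambda\oplus\Z\alpha}$ of order $p$. Positive definite lattice algebras are strongly rational \cite{DLM1}, and strong rationality passes to the fixed points of a finite cyclic group (\cite{Mi}, \cite{CM}; see also \cite{M3}). We take $U=U^{(1)}$.

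Suppose $U$ has a form over a field $K$. Let $\sigma$ be an automorphism of $\C$ fixing $K$, with $\sigma\zeta=\zeta^m$. The $K$-form gives a $\sigma$-semilinear automorphism of $U$. The standard $\Q$-form of the lattice algebra gives a $\sigma$-semilinear isomorphism $U\rightarrow U^{(m)}$. Together they give a linear isomorphism $\varphi:U\rightarrow U^{(m)}$ of graded vertex algebras.

Both weight one spaces are spanned by $\alpha(-1)\one$, so $\varphi$ sends this vector to $\pm\alpha(-1)\one$. Composing with $\alpha\mapsto-\alpha$ and changing the sign of $m$ if necessary, we may assume that the sign is positive. Then $\varphi$ commutes with the Heisenberg algebra, so $\varphi=\bigoplus_j\varphi_j\otimes1$ for isomorphisms $\varphi_j:V_\Lambda^j\rightarrow V_\Lambda^{mj}$. Comparing coefficients of $e^{(i+j)\alpha}$ in products gives
\[
 \varphi_{i+j}(Y(a,x)b)=Y(\varphi_ia,x)\varphi_jb\qquad(a\in V_\Lambda^i,\ b\in V_\Lambda^j).
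\]
Write $\varphi_p\one=s^p\one$ with $s\in\C^\times$, and replace $\varphi_j$ by $s^{-j}\varphi_j$. Then $\varphi_{j+p}=\varphi_j$, and the $\varphi_j$ combine to a graded automorphism $\varphi'$ of $V_\Lambda$ with $g\varphi'=\varphi'g^m$.

Since $\Lambda$ has no roots, $(V_\Lambda)_1=\C\otimes_\Z\Lambda$. The automorphism $\varphi'$ preserves the bilinear form on this space and the set $\Lambda$ of its weights on $V_\Lambda$. It therefore induces an isometry of $\Lambda$ conjugating $g^m$ to $g$. By (\ref{conj}), $m\equiv\pm1\pmod p$. Thus every automorphism of $\C$ fixing $K$ fixes $\zeta+\zeta^{-1}$, and so $\zeta+\zeta^{-1}\in K$.
\end{proof}

\begin{rema}
By Theorem \ref{integral}, a regular vertex operator algebra has a $\Z$-form containing a nonzero multiple of $\omega$ exactly when it has a $\Q$-form containing $\omega$. The field of definition is thus the only obstruction, and Proposition \ref{example} shows that the degree required is unbounded.
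\end{rema}

\end{document}
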